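# Good formal structures and nearby cycles for families of holonomic $\mathcal D$-modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an algebraic holonomic $\mathcal D$-module on a product $Y\times S$, with arbitrary irregular singularities, acquires a good formal structure and loses its slopes after a modification of the base $S$ alone. This relative form of the Kedlaya–Mochizuki theorem yields nearby cycles over bases of any dimension. They commute with base change, proper direct image, duality and products. We also prove a comparison theorem for nearby cycles without slope that requires no regularity.

## 1. Introduction

### 1.1. Nearby cycles for one function

Let $f$ be a function on a complex manifold and $M$ a holonomic $\mathcal D$-module. Malgrange [Mal] and Kashiwara [Kas83] attach to them a holonomic module $\psi_fM$, which computes the topological nearby cycles when $M$ is regular. For irregular $M$, Deligne [Del] considers all the modules $\psi_f(M\otimes E^{-\varphi})$, where $\varphi$ is a ramified polar part in $f$. In the algebraic case he proves that only finitely many are nonzero.

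On the topological side, Sabbah [Sab26] studies the de Rham complex with coefficients of moderate growth modulo rapid decay. In his introduction he expects it to be the de Rham complex of $\psi_fM$. This is known there for regular modules and on curves.

### 1.2. Nearby cycles for several functions

Over a base of dimension at least two, nearby cycles depend on the way the special fibre is approached. Maisonobe [Mai] shows that they behave well for modules *without slope*. In that case Kochersperger [Koc] proves the comparison theorem for regular modules. For constructible sheaves, a good situation can always be reached by modifying the base. This is due to Sabbah [Sab83], and to Orgogozo [Org] in the étale setting.

To my knowledge, no such theorem was available for irregular modules, except when the fibres are points. That case is the theorem of Kedlaya [Ked2] and Mochizuki [Moc] on good formal structures. The multifiltrations of [Sab87] and [DY] exist for all holonomic modules, but they concern a fixed divisor. See also [Wu] for regular modules.

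We treat the general algebraic case. Let $M$ be holonomic on $Y\times S$. We construct a projective modification $S'\to S$ and a normal crossing divisor $D\subset S'$ with the following properties.

1. **Formal structure** (Theorem 3.5). At each point $s\in S'$, after ramification, the completion of $M(*D)$ over $\mathcal D_Y[[t]]$ decomposes as
$$\widehat M_s\simeq\bigoplus_{\varphi\in\Phi_s}e^{\varphi}\,t^{\rho}\,\Psi_s^\varphi(M)((t)).$$
Here $\Phi_s$ is a good finite set of polar parts on the base. The $\Psi^\varphi_s(M)$ are holonomic $\mathcal D_Y$-modules with commuting endomorphisms $\rho_i$.
2. **Elimination of slopes** (Theorem 4.5). The inverse image of $M$ is without slope in every coordinate system adapted to $D$.
3. **Nearby cycles** (Propositions 2.7, 2.8 and 4.3). The $\Psi^\varphi_s$ commute with base change, proper direct image, duality and products. They are the iterated nearby cycles of $M\otimes E^{-\varphi}$, taken in any order.

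We then extend the comparison theorem of [Koc] to all modules without slope, regular or not (Theorem 5.3). For one function, this proves the statement expected in [Sab26]. The comparison theorem holds in the analytic category. The modification theorems are proved only in the algebraic one.

The Kedlaya–Mochizuki theorem is an input to the proof. We first blow up the base so that a lattice of $M$ has holonomic fibres. A linear symplectic transformation then turns its completion into a connection of finite rank. One fibre of that connection is a quotient of the completion of an algebraic connection on the base.

The first step imitates flattening by Quot schemes ([RG]; see [AZ] for noncommutative algebras). The second is a global analogue of the generic position argument of [KK]. Related completions appear in [LM] and [SS].

### 1.3. An example

Take $Y=\mathbb A^1$, $S=\mathbb A^2$ and $M=E^F$, with $F=y^2/t_1-2y/t_2$. Outside $t_1t_2=0$, the characteristic variety is the zero section. On the arc $(t_1,t_2)=(ct,t)$ we have
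$$F=\frac{(y-c)^2}{ct}-\frac ct .$$
Deligne's nearby cycles along this arc are the Dirac module at $y=c$, with exponential factor $-c/t$. They depend on $c$, so the origin must be blown up. The factor $-c/t$ then forces a second blow-up at $c=0$.

## 2. Formal decompositions and nearby cycle functors

This section defines the completion of a family, its formal decompositions and the associated nearby cycles. It then establishes their functorial properties.

### 2.1. Completion of a holonomic family

We use the following notation.

- Varieties are complex algebraic, points are closed, and $Y$ is smooth.
- A *pair* $(S,D)$ is a smooth variety of dimension $d$ with a simple normal crossing divisor. We put $U=S\setminus D$.
- A morphism of pairs $h:(T,D_T)\to(S,D)$ satisfies $h^{-1}(D)\subset D_T$.
- At $s\in S$ we take coordinates $t_1,\dots,t_d$ centred at $s$, with $D=\{\mathbf t=0\}$ and $\mathbf t=t_1\cdots t_p$. We put $\partial_i=\partial_{t_i}$ and $\theta_i=t_i\partial_i$.
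- $R=\mathbb C[[t_1,\dots,t_d]]$ has maximal ideal $\mathfrak m$. For a vector space $W$, we put $W((t))=W[[t_1,\dots,t_d]][1/\mathbf t]$.
- A *Kummer cover* at $s$ extracts $q$-th roots of $t_1,\dots,t_p$. We usually keep the same notation on it.
- $\Sigma=\,]-1,0]\subset\mathbb C$, for the lexicographic order. It is a set of representatives of $\mathbb C/\mathbb Z$.
- $E^\varphi$ is the rank one meromorphic connection $d+d\varphi$.

**Definition 2.1.** A *family* on $Y$ over $(S,D)$ is a holonomic $\mathcal D_{Y\times S}$-module $M=M(*D)$ whose characteristic variety, over $U$, contains no nonzero covector with vanishing $Y$-component.

We use the following standard properties of this non-characteristic condition ([HTT, Ch. 2], [Kas03, Ch. 4]).

- Every holonomic module satisfies it over a dense open subset of $S$. Indeed, the canonical 1-form vanishes on the set of characteristic covectors with zero $Y$-component. By generic smoothness, a component of this set that dominates $S$ lies in the zero section.
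- Over $U$, the characteristic variety is finite over $T^*Y\times U$. Hence $M$ is coherent over $\mathcal D_Y\otimes\mathcal O_U$, and its generic fibre is holonomic.
- Inverse images by maps $T\to U$, with $T$ smooth, have no higher Tor and satisfy the same condition.
- The condition is preserved by subquotients, duality, proper direct images in $Y$, and external products over $S$.

**Definition 2.2.** For $Y$ affine, let $M_s$ be the module of sections of $M$ over $Y\times\operatorname{Spec}\mathcal O_{S,s}$. The *completion* of $M$ at $s$ is
$$\widehat M_s=\mathcal D_Y[[t]]\otimes_{\mathcal D_Y\otimes\mathcal O_{S,s}}M_s ,$$
with $\partial_i$ acting by the Leibniz rule. For general $Y$, we make this construction on each affine open subset.

The ring $\mathcal D_Y[[t]]$ is the completion of a noetherian ring at a centrally generated ideal. It is therefore noetherian and flat over that ring. Its finitely generated modules are complete, and their submodules are closed. In particular, if $N\subset M_s$ is finitely generated and $N[1/\mathbf t]=M_s$, then
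$$\widehat M_s=\big(\varprojlim N/\mathfrak m^kN\big)[1/\mathbf t].\tag{1}$$

It matters that we complete $\mathcal D$ rather than $\mathcal O$. For example, $E^{y/t}$ has zero completion, because $1-t\partial_y$ is invertible in $\mathcal D_Y[[t]]$.

### 2.2. Formal decompositions

Let $\varphi\in R[1/\mathbf t]$. Let $W$ be a vector space with commuting endomorphisms $\rho_1,\dots,\rho_p$, each killed by a nonzero polynomial. We write $\operatorname{El}(\varphi,W,\rho)$ for $W((t))$, with $\theta_i$ and $\partial_j$ acting as
$$\theta_i+\theta_i(\varphi)+\rho_i\quad(i\le p),\qquad\partial_j+\partial_j(\varphi)\quad(j>p).$$

We normalize so that $\varphi$ contains no monomial of $R$ and the eigenvalues of the $\rho_i$ lie in $\Sigma$. This is achieved by multiplying by the exponential of an element of $R$, and by monomials on the generalized eigenspaces.

**Definition 2.3.** A *decomposition* of a family $M$ at $s$ is a $\mathcal D_Y[[t]]$-linear isomorphism, commuting with the $\partial_i$,
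$$\widehat M_s\simeq\bigoplus_{\varphi\in\Phi}\operatorname{El}(\varphi,W_\varphi,\rho).\tag{2}$$
Here $\Phi\subset R[1/\mathbf t]/R$ is finite, the $W_\varphi$ are nonzero holonomic $\mathcal D_Y$-modules, and the $\rho_i$ are $\mathcal D_Y$-linear.

**Lemma 2.4.** *The set $\Phi$ and the submodules $W_\varphi\subset\widehat M_s$ are unique. The existence of a decomposition is Zariski local on $Y$.*

*Proof.* Fix any normalized $\varphi$. Consider the elements killed by $\partial_j-\partial_j(\varphi)$ for all $j>p$, and by $b(\theta_i-\theta_i(\varphi))$ for all $i\le p$, for some polynomial $b$ with roots in $\Sigma$.

In the summand of index $\varphi$, comparison of coefficients shows that these are exactly the elements of $W_\varphi$. For a summand of index $\varphi'\ne\varphi$, choose $i$ such that $\varphi'-\varphi$ has a pole along $t_i$. On that summand, every operator $\theta_i-\theta_i(\varphi)-\lambda$ strictly lowers the $t_i$-adic order, so it is injective. This proves uniqueness.

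A decomposition restricts to smaller affine open subsets, because $W[[t]]=\mathcal D_Y[[t]]\otimes_{\mathcal D_Y}W$ for coherent $W$. By uniqueness, local decompositions glue. ∎

**Definition 2.5.** We call $M$ *decomposable* at $s$ if it has a decomposition on a Kummer cover. We then write $\Phi_s(M)=\Phi$ and define the *nearby cycles*
$$\Psi^\varphi_s(M)=W_\varphi,\qquad T_i=\exp(-2\pi\sqrt{-1}\,\rho_i).$$
We put $\Psi_s^\varphi(M)=0$ for $\varphi\notin\Phi$.

A set $\Phi$ is *good* if the difference of any two distinct elements of $\Phi\cup\{0\}$ has the form $ut^{-a}$, with $u\in R^\times$ and $a\in\mathbb N^p\setminus\{0\}$.

An algebraic flat connection $H$ on $U$ is the same as a family with $Y$ a point. It is *good* if at every point it is decomposable and $\Phi_s(H)$ is good.

A family $M$ is *good* if it is decomposable at every point and there is a good connection $H$ with $\Phi_s(M)\subset\Phi_s(H)$ for all $s$.

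The computation in Proposition 2.7 shows that these notions do not depend on the coordinates. A further Kummer cover replaces the $T_i$ by powers.

**Lemma 2.6.** *Let $G=\bigoplus_{\varphi\in\Phi}\operatorname{El}(\varphi,W_\varphi,\rho)$, where $\Phi$ is good and the $W_\varphi$ are arbitrary vector spaces. Put $L=\bigoplus W_\varphi[[t]]$. Let $G'\subset G$ be an $R[1/\mathbf t]$-submodule, stable under the $\partial_i$, such that $G'\cap L$ is $\mathfrak m$-adically closed in $L$. Then*
$$G'=\bigoplus_\varphi\operatorname{El}(\varphi,G'\cap W_\varphi,\rho).$$

*Proof.* We argue by induction on $|\Phi|$. After twisting, we may assume $0\in\Phi$. Write the other elements as $u_\varphi t^{-a_\varphi}$. The $a_\varphi$ are totally ordered, since otherwise some difference would not be a unit times a monomial.

Suppose $|\Phi|>1$, and let $a$ be the largest $a_\varphi$. The operator $P=t^a(\theta_1+\dots+\theta_p)$ preserves $L$ and $G'$. Put $c_\varphi=-|a|u_\varphi(0)$ if $a_\varphi=a$, and $c_\varphi=0$ for all other $\varphi\in\Phi$. Then $P-c_\varphi$ raises the $\mathfrak m$-adic order on $W_\varphi[[t]]$.

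Modulo each $\mathfrak m^kL$, the projection onto the summands with $c_\varphi=0$ is therefore a polynomial in $P$. By closedness, this projection preserves $G'\cap L$, and hence $G'$. It splits $\Phi$ into two nonempty parts, so induction applies.

Suppose now $\Phi=\{0\}$, and let $\sum w_at^a\in G'\cap L$. The joint eigenvalues of $\theta_1,\dots,\theta_d$ on the spaces $W_0t^a$ are disjoint for different $a$. The same argument gives $w_at^a\in G'$. Dividing by powers of $t_1,\dots,t_p$ and differentiating in the other variables gives $w_a\in G'$. Thus $G'\subset(G'\cap W_0)((t))$. The reverse inclusion follows from closedness. ∎

### 2.3. Functoriality

For a morphism of pairs $h:(T,D_T)\to(S,D)$, we write $h^*M$ for the inverse image localized along $D_T$.

**Proposition 2.7.** *If $M$ is good, so is $h^*M$. Let $u\in T$ and $s=h(u)$, and lift $h$ formally to Kummer covers. Then $\varphi\mapsto h^*\varphi$ is a bijection $\Phi_s(M)\to\Phi_u(h^*M)$, and*
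$$\Psi_u^{h^*\varphi}(h^*M)\simeq\Psi_s^\varphi(M).$$

*Proof.* Let $t'$ be coordinates at $u$. The completion of $h^*M$ is obtained from $\widehat M_s$ by extending scalars to $\mathcal D_Y[[t']][1/\mathbf t']$. This takes $W((t))$ to $W((t'))$.

For $i\le p$ we have $h^*t_i=v_i\prod_jt_j'^{\,a_{ij}}$, where $v_i$ is a unit and the monomial is not $1$. The gauge transformation $\prod_i(v_i/v_i(0))^{\rho_i}$ identifies the inverse image of $\operatorname{El}(\varphi,W,\rho)$ with $\operatorname{El}(h^*\varphi,W,\rho')$, where $\rho'_j=\sum_ia_{ij}\rho_i$.

Finally, $h^*$ takes a unit divided by a nontrivial monomial to an element of the same kind. So it is injective on good sets and preserves goodness. The same computation applies to $H$. ∎

**Proposition 2.8.** *Let $M$, $M_1$ and $M_2$ be good families.*

1. *Subquotients of $M$ are good, and $\Psi_s^\varphi$ is exact on them.*
2. *If $g:Y\to Y'$ is proper, the $\mathcal H^jg_+M$ are good and $\Psi^\varphi_s(\mathcal H^jg_+M)\simeq\mathcal H^jg_+\Psi_s^\varphi(M)$.*
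3. *The family $(\mathbb DM)(*D)$ is good and $\Psi_s^{-\varphi}\big((\mathbb DM)(*D)\big)\simeq\mathbb D\Psi^\varphi_s(M)$.*
4. *The family $M_1\boxtimes_SM_2$ is decomposable at every point, and*
$$\Psi_s^\varphi(M_1\boxtimes_SM_2)\simeq\bigoplus_{\varphi_1+\varphi_2=\varphi}\Psi_s^{\varphi_1}(M_1)\boxtimes\Psi_s^{\varphi_2}(M_2).$$

*Proof.* We work on a Kummer cover where the decompositions exist.

(1) Completion is exact, and $\mathcal D_Y[[t]]$-submodules of $\bigoplus W_\varphi[[t]]$ are closed. Apply Lemma 2.6.

(2) Factor $g$ through its graph. For a closed embedding, the transfer module $\mathcal T=\mathcal D_{Y'\leftarrow Y}$ is finitely presented over $\mathcal D_{Y'}$. Hence the completion of $g_+M$ is $\mathcal T[[t]]\otimes_{\mathcal D_Y[[t]]}\widehat M_s$. This functor takes $W[[t]]$ to $(g_+W)[[t]]$.

For a projection with proper fibre, take $Y'$ affine. Let $C(\cdot)$ be the relative Čech–de Rham complex for a finite affine cover of the fibre. For a coherent $\mathcal D_Y\otimes\mathcal O_{S,s}$-module $N$, consider the natural map
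$$\mathcal D_{Y'}[[t]]\otimes_{\mathcal D_{Y'}\otimes\mathcal O_{S,s}}C(N)\longrightarrow C(\widehat N).\tag{3}$$

Suppose first that $N=W\otimes\mathcal O_{S,s}$, with $W$ coherent over $\mathcal D_Y$. The right side of (3) is then $C(W)[[t]]$. The map is a quasi-isomorphism, because $C(W)$ has finitely generated cohomology by properness.

Every $N$ is a quotient of such a module, with coherent kernel. Both sides of (3) are exact in $N$ and uniformly bounded. By dimension shifting, (3) is always a quasi-isomorphism. Inverting $\mathbf t$, we see that the completed direct image is computed by
$$C(\widehat M_s)=\bigoplus\operatorname{El}(\varphi,C(W_\varphi),\rho).$$

(3) The ring $\widehat{\mathcal D}=\mathcal D_Y[[t]][1/\mathbf t]\langle\partial_1,\dots,\partial_d\rangle$ is flat over $\mathcal D_{Y\times S}$ on both sides, and $\widehat M_s=\widehat{\mathcal D}\otimes M_s$. So the dual can be computed over $\widehat{\mathcal D}$.

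Put $\xi_i=\theta_i-\theta_i(\varphi)$ for $i\le p$, and $\xi_j=\partial_j-\partial_j(\varphi)$ for $j>p$. Then $\widehat{\mathcal D}$ is flat over $\mathcal D_Y[\xi]$ on both sides, and
$$\operatorname{El}(\varphi,W,\rho)=\widehat{\mathcal D}\otimes_{\mathcal D_Y[\xi]}W,$$
where $\xi$ acts on $W$ by $(\rho,0)$. By the Koszul resolution, the dual of $W$ over $\mathcal D_Y[\xi]$ is its dual over $\mathcal D_Y$, shifted by $d$, with the transposed action. Changing sides with the logarithmic volume form gives $\operatorname{El}(-\varphi,\mathbb DW,-{}^t\rho)$. The required good connection is $H^\vee$.

(4) The completion of $M_1\boxtimes_SM_2$ is obtained from $\widehat M_{1,s}\otimes_R\widehat M_{2,s}$ by extending scalars to $\mathcal D_{Y_1\times Y_2}[[t]]$. This takes $W_1[[t]]\otimes_RW_2[[t]]$ to $(W_1\boxtimes W_2)[[t]]$. The exponential factors add, and so do the residues. ∎

**Lemma 2.9.** *Let $i:Y\to Y'$ be a closed embedding and $M$ a family on $Y$. If $i_+M$ is good, then $M$ is good, with the same connection $H$.*

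*Proof.* The functor $i^\natural=\operatorname{Hom}_{\mathcal D_{Y'}}(\mathcal T,\cdot)$ is a left inverse of $i_+$, by Kashiwara's equivalence. It preserves holonomicity and commutes with limits and filtered colimits. By (1), it takes the completion of $i_+M$ to that of $M$. It also takes $\operatorname{El}(\varphi,W,\rho)$ to $\operatorname{El}(\varphi,i^\natural W,\rho)$. ∎

## 3. Existence of good formal structures

We first take $Y=\mathbb A^n$. Let $A$ be the Weyl algebra and $A_{\le j}$ its Bernstein filtration. The group $\mathrm{Sp}_{2n}(\mathbb C)$ acts on $A$ and preserves this filtration. A *Lagrangian system* is the image $y=(y_1,\dots,y_n)$ of the standard coordinates under an element of this group. We write $\partial_y$ for the image of the standard derivations.

### 3.1. Lattices with holonomic fibres

A single term of the Hilbert function is enough to force holonomicity.

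**Lemma 3.1.** *Let $K\supset\mathbb C$ be a field and $N$ an $A_K$-module generated by $m_1,\dots,m_r$. Suppose that, for one $j$,*
$$\dim_K\sum_i(A_{\le j})_K\,m_i<\binom{j+n+1}{n+1}.$$
*Then $\operatorname{gr}N$ has dimension at most $n$.*

*Proof.* Otherwise, the submodule of $\operatorname{gr}N$ generated by some $m_i$ has dimension at least $n+1$. Then $n+1$ of the $2n$ variables are algebraically independent modulo its annihilator. The monomials of degree at most $j$ in these variables contradict the inequality. ∎

Fix $r$, $j$ and $e<\binom{j+n+1}{n+1}$. Let $\mathbb G$ be the Grassmannian of subspaces $K_z\subset A_{\le j}^r$ of codimension $e$. For $z\in\mathbb G$, put $N_z=A^r/AK_z$.

**Lemma 3.2.** *There are finitely many Lagrangian systems $y^{(\nu)}$ such that each $N_z$ is finitely generated over one of the rings $\mathbb C[y^{(\nu)}]$.*

*Proof.* By noetherian induction, it suffices to find one system that works on a dense open subset of a given irreducible affine subvariety $Z\subset\mathbb G$.

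Filter the universal module over $A\otimes\mathcal O(Z)$ by the images of the Bernstein filtration. Its graded module is supported on a closed family of cones $C\subset Z\times\mathbb C^{2n}$. The support of $\operatorname{gr}N_z$ lies in $C_z$. By Lemma 3.1 over $\mathbb C(Z)$, the generic fibre of $C$ has dimension at most $n$. So the same holds for some fibre $C_{z_0}$.

The group $\mathrm{Sp}_{2n}$ acts transitively on $\mathbb P^{2n-1}$, and $(n-1)+(n-1)<2n-1$. By Kleiman's transversality theorem, a general Lagrangian subspace $\{y=0\}$ meets $C_{z_0}$ at most at the origin. By properness of projective space, this remains true for $z$ near $z_0$.

For such $z$, the graded Nakayama lemma shows that $\operatorname{gr}N_z$ is finite over $\mathbb C[y]$. Hence so is $N_z$. ∎

### 3.2. Reduction to a connection on the base

**Proposition 3.3.** *Let $M$ be a family on $\mathbb A^n$, let $s\in S$, and let $y$ be a Lagrangian system. Assume that:*

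1. *there is a finitely generated $A\otimes\mathcal O_{S,s}$-submodule $N\subset M_s$ such that $N[1/\mathbf t]=M_s$ and $N/\mathfrak mN$ is finite over $\mathbb C[y]$;*
2. *$H=M/\sum y_iM$ is a good connection.*

*Then $M$ is decomposable at $s$, and $\Phi_s(M)\subset\Phi_s(H)$.*

*Proof.* Pass to a Kummer cover on which $H$ has a decomposition. Put $B=\mathbb C[y][[t]]$. The completion $\widehat N\subset\widehat M_s$ is finite over $B$, by assumption 1 and the complete Nakayama lemma.

*The fibre at $y=0$.* The $R$-module $\widehat N/y\widehat N$ is finite. By Nakayama's lemma, it is generated by the image of $N$. Hence the horizontal map
$$\widehat H_s\longrightarrow Q:=\widehat M_s/y\widehat M_s$$
is surjective. Lemma 2.6 applies to its kernel, since submodules of finite $R$-modules are closed. Therefore
$$Q=\bigoplus_{\varphi\in\Phi_s(H)}\operatorname{El}(\varphi,Q_\varphi,\rho),\qquad\dim_{\mathbb C}Q_\varphi<\infty .$$

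*The formal neighbourhood of $y=0$.* Let $\widetilde N$ be the $y$-adic completion of $\widehat N$, and put $\widetilde M=\widetilde N[1/\mathbf t]$. The Taylor projector $\sum_\alpha(-y)^\alpha\partial_y^\alpha/\alpha!$ identifies $\widetilde N$ with $(\widehat N/y\widehat N)[[y]]$.

The $\partial_i$ commute with $A$ and send $\widehat N$ into some $\mathbf t^{-c}\widehat N$. They therefore extend to $\widetilde M$ and commute with this projector. We obtain
$$\widetilde M=\mathbb C[[y,t]]\otimes_RQ=\bigoplus_\varphi\operatorname{El}(\varphi,Q_\varphi[[y]],\rho).\tag{4}$$

*Descent.* Let $P$ be a finite $B$-module with a compatible action of $\partial_y$. Each $P/\mathfrak m^kP$ is a finite $\mathbb C[y]$-module with a connection. It is thus locally free, and it embeds in its $y$-adic completion. Since $P$ is $\mathfrak m$-adically complete, it embeds in its $y$-adic completion as an $\mathfrak m$-adically closed submodule.

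Apply this to $\widehat N$ and to the modules $\widehat N/\mathbf t^c\widehat N$. We find that $\widehat M_s\subset\widetilde M$, and that $\widehat M_s\cap\widetilde N=\widehat N$ is closed in $\widetilde N$. The module $\bigoplus Q_\varphi[[y,t]]$ lies in some $\mathbf t^{-c}\widetilde N$, so its intersection with $\widehat M_s$ is closed in it.

Lemma 2.6, applied to (4), now gives
$$\widehat M_s=\bigoplus_\varphi\operatorname{El}(\varphi,W_\varphi,\rho),\qquad W_\varphi=\widehat M_s\cap Q_\varphi[[y]].$$
The $W_\varphi$ are $A$-modules, and the equality is $A[[t]]$-linear by continuity.

*Holonomicity.* A strictly increasing chain of $\mathbb C[y]$-submodules $W'\subset W_\varphi$ gives a strictly increasing chain of submodules $W'((t))$ of the noetherian $B[1/\mathbf t]$-module $\widehat M_s$. So $W_\varphi$ is finite over $\mathbb C[y]$. It is therefore holonomic, as holonomicity is invariant under $\mathrm{Sp}_{2n}$. ∎

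### 3.3. The formal structure theorem

Let $S$ be an irreducible variety and $S^\circ\subset S$ a smooth dense open subset. A *model* of $(S,S^\circ)$ is a pair $(S',D)$ with a projective birational morphism $S'\to S$ that identifies $S'\setminus D$ with an open subset of $S^\circ$. A module given over $S^\circ$ extends to any model: restrict it to $S'\setminus D$ and take the direct image.

**Theorem 3.4** (Kedlaya [Ked2, §8], Mochizuki [Moc]). *Every algebraic flat connection on $S^\circ$ is good on some model. On any pair, the set of points where a given connection has a good formal structure is Zariski open* [Ked2, Ked3].

The regular summands in these references have the form $\operatorname{El}(0,W,\rho)$, by [Ked1, §4.1]. Any proper modification is dominated by a model in our sense, and goodness persists by Proposition 2.7.

**Theorem 3.5.** *Let $Y$ be a smooth variety and $M$ a holonomic module on $Y\times S^\circ$. Then $M$ is a good family on some model of $(S,S^\circ)$.*

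*Proof.* We shrink $S^\circ$ freely. We may assume that it is affine and that $M$ is non-characteristic over it.

Suppose first that $Y=\mathbb A^n$. Choose generators $m_1,\dots,m_r$ of $M$ over $A\otimes\mathcal O(S^\circ)$, and put
$$F_j=\sum_i(A_{\le j}\otimes\mathcal O(S^\circ))\,m_i.$$
The generic fibre of $M$ is holonomic, so $F_j$ has rank $O(j^n)$. Fix $j$ for which this rank $e$ is less than $\binom{j+n+1}{n+1}$. Shrink $S^\circ$ so that $F_j$ is locally free. The relations among the $m_i$ in degree at most $j$ then define a morphism $\gamma:S^\circ\to\mathbb G$.

Take the systems $y^{(\nu)}$ of Lemma 3.2, and put $H_\nu=M/\sum_iy_i^{(\nu)}M$. Holonomicity is characterized by the vanishing of Ext groups, so it is invariant under automorphisms of $A\otimes\mathcal D(S^\circ)$. Thus $H_\nu$ is the restriction of a holonomic module to $\{0\}\times S^\circ$, and is holonomic. After shrinking, every $H_\nu$ is a connection.

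Apply Theorem 3.4 to $H=\bigoplus H_\nu$ and to the closure of the graph of $\gamma$ in $S\times\mathbb G$. We obtain a model $(S',D)$ on which $H$ is good and to which $\gamma$ extends. Each $H_\nu$ is good, by Proposition 2.8(1).

Let $s\in S'$, and let $N\subset M_s$ be generated by the $m_i$ over $A\otimes\mathcal O_{S',s}$. The relations in the tautological subbundle hold outside $D$, so they hold in $N$. Hence $N/\mathfrak mN$ is a quotient of $N_{\gamma(s)}$, and is finite over some $\mathbb C[y^{(\nu)}]$. By Proposition 3.3, $M$ is decomposable at $s$ and $\Phi_s(M)\subset\Phi_s(H)$.

For general $Y$, choose a finite affine cover $(Y_\alpha)$ and closed embeddings $i_\alpha:Y_\alpha\to\mathbb A^n$. Apply the first case to $\bigoplus_\alpha i_{\alpha+}(M|_{Y_\alpha\times S^\circ})$. By Proposition 2.8(1) and Lemma 2.9, all the restrictions to the $Y_\alpha$ are good on the resulting model, with the same $H$. Lemma 2.4 finishes the proof. ∎

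## 4. Elimination of slopes

We show that good families are without slope, and we identify their nearby cycles with those of Maisonobe. We then remove the localization along $D$.

### 4.1. Good families are without slope

Let $t_1,\dots,t_r$ be part of a coordinate system. Let $V_0$ be the ring of differential operators generated by functions and by vector fields logarithmic along $t_1\cdots t_r=0$.

**Definition 4.1** ([Mai]; [Koc, Def. 2.2]). A coherent $\mathcal D$-module is *without slope* along $t_1,\dots,t_r$ if, for every local section $x$ and every $i\le r$, there is a nonzero polynomial $b$ such that $b(\theta_i)x\in t_iV_0x$.

Equivalently, every finitely generated $V_0$-submodule satisfies the conditions $(b_i)$ of Appendix A. By Lemma A.1, modules without slope are stable under subquotients and extensions. The condition passes to the analytification.

If $M$ is without slope and the $t_i$ are invertible on it, Lemma A.2 provides a *canonical lattice* $V$. This is the part of the Malgrange–Kashiwara multifiltration where all indices are negative. Put
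$$\Psi_tM=V/(t_1,\dots,t_r)V .$$
Its generalized eigenspaces for the $\theta_i$ are the $\operatorname{gr}_\alpha M$ with $\alpha\in[-1,0[^r$, so it is the nearby cycle module of [Mai] and [Koc, §2.2]. Maisonobe proves that $\Psi_tM\simeq\psi_{t_{\sigma(1)}}\cdots\psi_{t_{\sigma(r)}}M$ for every permutation $\sigma$.

**Proposition 4.2.** *A good family over $(S,D)$ is without slope along $Y\times D'$, for every simple normal crossing divisor $D'\supset D$.*

*Proof.* We may assume that $Y$ and $S$ are affine and that $D'=\{t_1\cdots t_r=0\}$ in étale coordinates. Fix $i\le r$ and a finitely generated $V_0$-submodule $L\subset M$. The operator $\theta_i$ acts on $L/t_iL$, linearly over the noetherian ring $\Lambda=\mathcal D_Y\otimes\mathcal O(S)$.

*A relation at each point.* We claim that for each $s\in S$, a nonzero polynomial $b_s(\theta_i)$ kills $\mathcal D_Y[[t]]\otimes_\Lambda(L/t_iL)$, where the completion is taken at $s$. This is clear if $t_i(s)\neq0$.

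Otherwise, put $\mathcal V=\mathcal D_Y[[t]]\otimes_\Lambda V_0$. Take a decomposition on a Kummer cover with coordinates $\tau$. Write $\varphi=u_\varphi\tau^{-a_\varphi}$ for $\varphi\ne0$, and put $a_0=0$. Consider the $\mathcal V$-module
$$L'=\bigoplus_\varphi W_\varphi[[\tau]][\tau^{-a_\varphi}].\tag{5}$$

It is finitely generated. Indeed, if $a_{\varphi,j}>0$, then $\theta_j$ acts as a unit times $\tau^{-a_\varphi}$, plus an operator preserving each $\tau^{-ka_\varphi}W_\varphi[[\tau]]$. By induction on $k$, the summand is generated by $W_\varphi[[\tau]]$.

It also satisfies $(b_i)$. If $a_{\varphi,i}>0$, then $t_i$ is invertible on the summand. Otherwise, multiplication by $\theta_i(\varphi)$ sends the summand into its multiple by $\tau_i$. Then $\theta_i$ acts modulo $\tau_i$ as $\rho_i/q$, or as $0$ if $\{t_i=0\}$ is not in $D$. Iterating at most $q$ times gives a relation modulo $t_i$.

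By flatness, $\mathcal D_Y[[t]]\otimes_\Lambda L$ embeds in $\widehat M_s$. Being finitely generated over $\mathcal V$, it lies in some $\mathbf t^{-c}L'$. Lemma A.1 proves the claim.

*A global relation.* Let $x\in L/t_iL$. Choose $b\ne0$ so that the annihilator of $b(\theta_i)x$ in $\Lambda$ is maximal, and put $P=\Lambda\,b(\theta_i)x$. By maximality, every nonzero polynomial in $\theta_i$ is injective on $P$.

By flatness, $b_s(\theta_i)$ is both injective and zero on the completion of $P$ at $s$. Hence $P=\mathfrak m_sP$ for every $s$.

If $P\neq0$, it has a simple quotient. This quotient has countable dimension, so by Dixmier's lemma the central subring $\mathcal O(S)$ acts on it by evaluation at a point $s$. This contradicts $P=\mathfrak m_sP$. Thus $b(\theta_i)x=0$. Taking $L$ generated by one section gives the result. ∎

**Proposition 4.3.** *Let $M$ be good and $\varphi\in\Phi_s(M)\cup\{0\}$. On an étale neighbourhood of $s$ in a Kummer cover, $\varphi$ is a section of $\mathcal O(*D)$ and $M\otimes E^{-\varphi}$ is good. Moreover, compatibly with monodromy,*
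$$\Psi_s^\varphi(M)\simeq\Psi_{t_1,\dots,t_p}(M\otimes E^{-\varphi})\big|_{Y\times\{s\}}.$$

*Proof.* Let $H$ be as in Definition 2.5. Pass to a Kummer cover on which $M$ and $H$ have decompositions at $s$.

Taylor expansion in $t_i$ makes $H$ a differential module over $\mathbb C(D_i)((t_i))$, where $D_i=\{t_i=0\}$. Its Levelt–Turrittin factors have coefficients algebraic over $\mathbb C(D_i)$, and they are unchanged by extension of constants. Over $\operatorname{Frac}\mathbb C[[t_j:j\ne i]]$, they are the $t_i$-polar parts of the elements of $\Phi_s(H)$.

Thus the coefficient of $t_i^{-k}$ in $\varphi$ is an algebraic series, for all $i\le p$ and $k>0$. Our normalized $\varphi$ is a finite sum of truncations of these polar parts. So it is algebraic, and is defined on an étale neighbourhood.

The connection $H\otimes E^{-\varphi}$ has a good formal structure at $s$, hence near $s$ by Theorem 3.4. At each point its exponential factors include those of $M\otimes E^{-\varphi}$. This last family is therefore good, and we are reduced to $\varphi=0$.

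Let $V$ be the canonical lattice of $M$. The proof of Proposition 4.2, with $q=1$, shows that (5) satisfies the conditions $(b_i)$ with roots in $\Sigma$. By uniqueness in Lemma A.2, $\mathcal D_Y[[t]]\otimes_\Lambda V=L'$. Hence $V/\mathfrak m_sV=L'/\mathfrak mL'=W_0$. ∎

**Corollary 4.4.** *Let $M$ be good, and let $\gamma:(C,0)\to(S,s)$ be a map from a smooth curve whose image is not contained in $D$. The nonzero nearby cycles of $\gamma^*M$ in Deligne's sense are the $\Psi_s^\varphi(M)$, with exponential factors $\gamma^*\varphi$. As $\mathcal D_Y$-modules, they depend only on $s$.*

*Proof.* Over a curve, every exponential twist of a good family is good. Apply Propositions 2.7 and 4.3. ∎

### 4.2. The elimination theorem

**Theorem 4.5.** *Let $Y$ and $S$ be smooth varieties, with $S$ irreducible, and let $M$ be holonomic on $Y\times S$. There is a model $\pi:(S',D)\to S$ such that:*

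1. *$(\pi^*M)(*D)$ is a good family;*
2. *every cohomology module of the unlocalized inverse image $L\pi^*M$ is without slope along $Y\times D'$, for every locally defined simple normal crossing divisor $D'\supset D$.*

*Proof.* By Theorem 3.5, Proposition 2.8(1) and noetherian induction, $S$ is a finite disjoint union of smooth irreducible strata $S_k$, with $S_0$ open, having the following property. Each $\overline{S_k}$ has a model $(S_k',D_k)$, with $S_k'\setminus D_k=S_k$, on which all cohomology modules of the restriction of $M$ to $Y\times S_k$ are good.

By [RG, §5.7], $S_k'$ is dominated by the blow-up of an ideal of $\mathcal O_{\overline{S_k}}$ that is trivial on $S_k$. Let $J_k\subset\mathcal O_S$ be the preimage of this ideal.

By Hironaka's theorem, there is a model with $D=\pi^{-1}(S\setminus S_0)$ on which the following ideals become invertible: the $J_k$, the ideals of $\overline{S_k}$ for $k\ne0$, and the ideals of $\overline{S_k}\setminus S_k$.

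Let $Z$ be a connected stratum of $(S',D)$. It maps into a single $S_k$. The ideal $J_k\mathcal O_{\overline Z}$ is locally principal and trivial on $Z$, so it is invertible. Hence $Z\to S_k$ extends to a morphism of pairs
$$(\overline Z,\overline Z\setminus Z)\longrightarrow(S_k',D_k).$$
Inverse images by $Z\to S_k$ are non-characteristic for our modules. By Proposition 2.7, the cohomology modules of the restriction of $L\pi^*M$ to $Y\times Z$ extend to good families $P$ over $\overline Z$. For the open stratum, this proves (1).

By the localization triangles, $L\pi^*M$ is an iterated extension of shifts of the direct images of these families. It suffices to prove (2) for each such direct image.

Write $\overline Z=\{t_1=\dots=t_c=0\}$ and $D'=\{t_1\cdots t_r=0\}$. The direct image is $P[\partial_1,\dots,\partial_c]$. Each of its finitely generated $V_0$-submodules lies in one of the form $\bigoplus_{|a|\le l}\partial^aL$, with $L\subset P$ finitely generated.

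For $i\le c$, this module is killed by a polynomial in $\theta_i$. For $c<i\le r$, it satisfies $(b_i)$ by Proposition 4.2. We conclude by Lemma A.1. ∎

## 5. Comparison theorem

This section is analytic. Let $Z$ be a complex manifold and $X=Z\times\Delta^p$, with coordinates $t_1,\dots,t_p$ on the polydisc. Put $\mathfrak m=(t_1,\dots,t_p)$. We work on $Z\times\mathbb R^p$, which covers the corner $Z\times(S^1)^p$ of the real blow-up. Inverse images from $Z=Z\times\{0\}$ are omitted from the notation.

### 5.1. Moderate and flat functions

A *box* is a set
$$\Omega=Z_0\times\{0<|t_j|<\varepsilon,\ |\arg t_j-\vartheta_j|<\delta\text{ for all }j\},$$
where $Z_0\subset Z$ is a polydisc, $\varepsilon<1$ and $\delta<\pi/4$. Put $\|t\|=\max|t_j|$.

Let $I^k(\Omega)$ be the space of holomorphic functions that are $O(\|t\|^k)$ on every strictly smaller box, and let $I^\infty=\bigcap I^k$. By Cauchy's inequalities, these spaces are stable under $\mathcal D_Z$ and the $\theta_j$.

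**Definition 5.1.** Let $\mathcal G$ be the sheaf on $Z\times\mathbb R^p$ of germs of $I^0[1/\mathbf t]/I^\infty[1/\mathbf t]$. For a $\mathcal D_X$-module $M$, put
$$\operatorname{DR}^{\mathcal G}M=(\omega_X\otimes_{\mathcal O_X}\mathcal G)\otimes^L_{\mathcal D_X}M\,[-\dim X].$$

For $p=1$, $\mathcal G$ is the sheaf of functions of moderate growth modulo those of rapid decay.

**Lemma 5.2.** *The action of $V_0$ on $\mathcal G$ extends to $\widehat V_0=\prod_{a\in\mathbb N^p}t^a\,\mathcal D_Z[\theta]$, and likewise for the right action on $\omega_X\otimes\mathcal G$. The Koszul complex of $\theta_1,\dots,\theta_p$ on $\mathcal G$ is a resolution of $\mathcal O_Z$.*

*Proof.* For the first assertion, it suffices to show that $I^0/I^\infty=\varprojlim I^0/I^k$ on each box. We use the Borel–Ritt argument. Let $f_k\in I^k$ for $k\ge2$, and put
$$\ell=\sum_je^{-\sqrt{-1}\vartheta_j}t_j,\qquad\chi_k=1-e^{-c_k/\ell}\quad(c_k>0).$$
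Then $1-\chi_k\in I^\infty$ and $|\chi_k|\le\sqrt2\,c_k/\|t\|$.

Exhaust $\Omega$ by smaller boxes. Choose $c_k$ so that $|\chi_kf_k|\le2^{-k}\|t\|^{k-1}$ on the $k$-th one. Then $\sum\chi_kf_k$ is congruent to $\sum_{k<l}f_k$ modulo $I^l$, for every $l$.

On $I^0[1/\mathbf t]$, the Koszul complex resolves $\mathcal O(Z_0)$. This follows by integrating from a base point in each sector in turn. On $I^\infty[1/\mathbf t]$, the operator $\sum\theta_j$ is invertible, with inverse
$$f\longmapsto\int_0^1f(z,\lambda t)\,\frac{d\lambda}\lambda.$$
This operator is also null-homotopic on the Koszul complex, which is therefore acyclic. ∎

### 5.2. The comparison isomorphism

**Theorem 5.3.** *Let $M$ be a coherent $\mathcal D_X$-module without slope along $t_1,\dots,t_p$. There is a functorial isomorphism*
$$\operatorname{DR}^{\mathcal G}M\simeq\operatorname{DR}_Z\Psi_tM.$$
*Under it, analytic continuation around $t_j=0$ corresponds to $\exp(-2\pi\sqrt{-1}\,\theta_j)$.*

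*Proof.* Inverting $\mathbf t$ preserves the hypothesis and changes neither side [Koc, Cor. 2.15]. So we may assume $M=V[1/\mathbf t]$, where $V$ is the canonical lattice. Write $\Psi=V/\mathfrak mV$, and let $\rho_j$ be the action of $\theta_j$ on $\Psi$.

*The completed lattice.* By Lemma A.2,
$$\mathfrak m^kV/\mathfrak m^{k+1}V=\bigoplus_{|a|=k}t^a\Psi.$$
The joint eigenvalues of $\theta$ on $t^a\Psi$ lie in $\Sigma^p+a$. So the part of $V/\mathfrak m^kV$ with eigenvalues in $\Sigma^p$ maps isomorphically onto $\Psi$. These splittings are $\mathcal D_Z[\theta]$-linear and compatible as $k$ varies. They give $\varprojlim V/\mathfrak m^kV=\Psi[[t]]$, and hence maps
$$\widehat V_0\otimes^L_{V_0}V\longrightarrow\Psi[[t]]\longleftarrow\widehat V_0\otimes^L_{\mathcal D_Z[\theta]}\Psi.\tag{6}$$

We check that both are quasi-isomorphisms. Locally, take a resolution $F_\bullet\to V$ by free $V_0$-modules of finite rank, as long as needed for the degree under consideration. Since $t_1,\dots,t_p$ is a regular sequence on $V$, the complex $F_\bullet/\mathfrak mF_\bullet$ resolves $\Psi$.

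Let $K$ be a small compact polydisc. Free modules are acyclic on $K$, and $K$ has finite cohomological dimension. So this resolution stays exact on sections over $K$.

Consider the augmented complex $\widehat V_0\otimes F_\bullet\to\Psi[[t]]$, with all coefficients of the series taken over $K$. It is complete for the $\mathfrak m$-adic filtration. Its graded pieces are sums of copies of the preceding exact complex, so it is exact. Shrinking $K$ to a point gives exactness on stalks. The same argument, with a free resolution of $\Psi$, treats the second map.

*The de Rham complex.* Since $\mathcal D_X[1/\mathbf t]=V_0[1/\mathbf t]$, Lemma 5.2 and (6) give
$$\operatorname{DR}^{\mathcal G}M\,[\dim X]\simeq(\omega_X\otimes\mathcal G)\otimes^L_{V_0}V\simeq(\omega_Z\otimes\mathcal G)\otimes^L_{\mathcal D_Z[\theta]}\Psi.\tag{7}$$
Here we use the form $\bigwedge dt_j/t_j$, so that $\theta_j$ acts on the right as $-\theta_j$.

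Let $\mathcal N$ be the space of finite linear combinations of the functions $t^\alpha(\log t)^k$, with $\alpha\in\mathbb C^p$ and $k\in\mathbb N^p$. We claim that $\mathcal O_Z\otimes\mathcal N\to\mathcal G$ induces an isomorphism on the last term of (7).

Locally, $\Psi$ has a finite filtration on whose quotients the $\rho_j$ are scalars $\lambda_j$. For such a quotient, it suffices to compare the Koszul complexes of the $\theta_j+\lambda_j$ on the two sheaves. Both resolve $\mathcal O_Z\,t^{-\lambda}$. For $\mathcal G$, this is Lemma 5.2 after multiplication by $t^{-\lambda}$. The claim follows.

Thus $\operatorname{DR}^{\mathcal G}M$ is obtained by applying $\operatorname{DR}_Z$ to the Koszul complex of the $\theta_j+\rho_j$ on $\mathcal N\otimes\Psi$. That complex resolves $t^{-\rho}\Psi\simeq\Psi$. Analytic continuation acts on it by $\exp(-2\pi\sqrt{-1}\rho_j)$. All the maps used are functorial and compatible with analytic continuation. ∎

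For $p=1$, every holonomic module is without slope. Applied to a graph embedding, the theorem gives the identification expected in [Sab26]. For regular holonomic modules, [Koc, Th. 3.6] identifies both sides with the topological nearby cycles.

The graph embedding also gives the form of our results for an arbitrary morphism.

**Corollary 5.4.** *Let $f:Y\to S$ be a morphism of smooth algebraic varieties, with $S$ irreducible. Let $M$ be the direct image of a holonomic $\mathcal D_Y$-module by the graph of $f$. There is a model $\pi:(S',D)\to S$ on which $M$ is good and its inverse image is without slope.*

*For $s\in S'$, the modules $\Psi^\varphi_s(M)$ are holonomic and supported on $f^{-1}(\pi(s))$, and only finitely many are nonzero. Let $\varphi\in\Phi_s(M)\cup\{0\}$. Near $s$ on a Kummer cover, let $Z$ be the product of $Y$ with the stratum through $s$. Then, for every permutation $\sigma$,*
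$$\operatorname{DR}^{\mathcal G}(M\otimes E^{-\varphi})\simeq\operatorname{DR}_Z\,\psi_{t_{\sigma(1)}}\cdots\psi_{t_{\sigma(p)}}(M\otimes E^{-\varphi}).$$
*The iterated nearby cycle module on the right restricts to $\Psi_s^\varphi(M)$ on $Y\times\{s\}$.*

*Proof.* Combine Theorem 4.5, Propositions 4.2 and 4.3, Theorem 5.3 and Maisonobe's iteration formula. The assertion on supports follows from (1), since $N/\mathfrak mN$ is supported on $f^{-1}(\pi(s))$. ∎

## Appendix A. Lattices and Bernstein relations

We recall some standard arguments on $V$-filtrations ([Kas83], [Mai]), in a form that also covers completed rings.

Let $\mathcal V$ be a noetherian $\mathbb C$-algebra. Let $t_1,\dots,t_r$ be commuting elements, and let $\theta_1,\dots,\theta_r$ be commuting elements, such that
$$t_i\mathcal V=\mathcal Vt_i,\qquad[\theta_i,\mathcal V]\subset t_i\mathcal V,\qquad[\theta_i,t_j]=\delta_{ij}t_j.$$
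A finitely generated module $L$ *satisfies* $(b_i)$ if $b(\theta_i)L\subset t_iL$ for some nonzero polynomial $b$.

**Lemma A.1.** *Condition $(b_i)$ is stable under submodules, quotients and extensions.*

*Proof.* Quotients and extensions are immediate. Let $L'\subset L$. By noetherianity, the $t_i$-power torsion of $L/L'$ is killed by some $t_i^k$. Hence $L'\cap t_i^{k+1}L\subset t_iL'$. The operator $b(\theta_i)b(\theta_i-1)\cdots b(\theta_i-k)$ sends $L$ into $t_i^{k+1}L$, so it sends $L'$ into $t_iL'$. ∎

Let $M$ be a $\mathcal V$-module on which the $t_i$ are invertible. A *lattice* is a finitely generated submodule $L$ with $L[1/t_1\cdots t_r]=M$.

**Lemma A.2.** *Suppose that some lattice satisfies all the $(b_i)$. Then there is a unique lattice $V$ satisfying them with roots in $\Sigma$. Moreover, $t_j$ is injective on $V/(t_1,\dots,t_{j-1})V$ for every $j$.*

*Proof.* Replacing $L$ by $t_i^{-1}L$ lowers all roots of index $i$ by $1$. If $\lambda$ is such a root, of multiplicity $k$, then replacing $L$ by $t_iL+(\theta_i-\lambda)^kL$ moves it to $\lambda+1$. Neither operation affects the other indices. This proves existence.

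Let $V$ and $V'$ be two such lattices, with $V'\subset t^{-c}V$ and $c\in\mathbb N^r$. If $c_i>0$, the map
$$V'/t_iV'\to t^{-c}V/t_it^{-c}V$$
is zero, because $\theta_i$ has disjoint eigenvalues on its source and target. So $c_i$ can be lowered. Hence $V'\subset V$, and equality follows by symmetry.

Finally, put $P=V/(t_1,\dots,t_{j-1})V$. Apply the Koszul complex of $t_1,\dots,t_{j-1}$ to the inclusion $V\subset t_j^{-1}V$. The long exact sequence shows that the kernel of $t_j$ on $P$ is a $\theta_j$-equivariant subquotient of $(t_j^{-1}V/V)^{j-1}$. Its eigenvalues therefore lie in $\Sigma-1$.

For large $k$, this kernel also embeds in $P/t_j^kP$, where the eigenvalues lie in $\Sigma+\mathbb N$. It is therefore zero. ∎
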